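# Borcherds products and the fake monster Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Borcherds product of signature $(n,2)$, $3\le n\le 20$, of any level, has a power which is a product of integral powers of quasi-pullbacks of one automorphic form, the denominator function $\Phi_{12}$ of the fake monster Lie algebra. In higher dimension the same holds with another single form in place of $\Phi_{12}$. The main tool is a modularity criterion for formal $q$-series which assumes neither convergence nor bounds on coefficients. As applications we express the denominator functions and root multiplicities of Lorentzian Kac–Moody algebras through those of the fake monster, and we show that $\Phi_{12}$ gives all relations between Noether–Lefschetz divisors on the moduli spaces of polarized K3 surfaces.

## §0. Introduction

The denominator function of the fake monster Lie algebra,
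$$
\Phi_{12}(z)=\sum_{w\in\mathcal W}\det(w)\sum_{j\ge1}\tau(j)\,e\bigl(-j(w\rho,z)\bigr)
=e\bigl(-(\rho,z)\bigr)\prod_{\alpha>0}\bigl(1-e(-(\alpha,z))\bigr)^{p_{24}(1-\alpha^2/2)},
\tag{0.1}
$$
is an automorphic form of weight $12$ for the even unimodular lattice $II_{26,2}$ (see [Bo1], [Bo2]). Here $e(x)=\exp(2\pi ix)$, and $\mathcal W$ and $\rho$ are the Weyl group and the Weyl vector of $II_{25,1}$. The coefficients are defined by $\Delta=\sum\tau(j)q^j$ and $\Delta^{-1}=\sum p_{24}(j)q^{j-1}$.

Gritsenko and Nikulin [GN1] constructed many Lorentzian Kac–Moody algebras of rank three whose denominator functions are Borcherds products for paramodular groups. They singled out the problem of finding the Fourier expansion of such a product. They solved it in many cases by identifying the product with an arithmetic lifting, or with a multiplicative Hecke transform of one. There are now strong finiteness and classification theorems in this theory ([LW], [SWW]). However, as noted in [SWW], algebras with cuspidal denominator are still known only through generators and relations, and their imaginary simple roots are hard to describe.

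In this paper we show that, up to dimension $20$, the function (0.1) generates all Borcherds products, reflective or not. Let $V$ be a rational quadratic space of signature $(n,2)$. An isometric embedding $\iota:V\to II_{26,2}\otimes\mathbb Q$ defines the quasi-pullback $\iota^*\Phi_{12}$, a holomorphic automorphic form for an arithmetic subgroup of $O(V)$. Our main result (Theorem 4.3) is the following.

*Let $3\le n\le20$, and let $\Psi$ be a Borcherds product for an even lattice in $V$. Then there are embeddings $\iota_1,\dots,\iota_r$, integers $M>0$, $a_1,\dots,a_r$, and a constant $C$ such that*
$$
\Psi^M=C\prod_{i=1}^r(\iota_i^*\Phi_{12})^{a_i}.
\tag{0.2}
$$

For any $m\ge1$ the same is true in the range $3\le n\le 24m-4$, with $\Phi_{12}$ replaced by the Borcherds lifting of $\Delta^{-m}$.

The quasi-pullback was introduced in [Bo2] and [BKPS]. It has been used to construct particular cusp forms [GHS], particular relations between divisors [LO] and particular denominator functions ([GN1, Remark 4.4], [GN2]). Ma [Ma] proved that a quasi-pullback of a Borcherds product is again a Borcherds product, and (0.2) is a converse to this. The embedding trick of [Bo3, §8] also writes a product through restrictions from higher dimension, but the forms restricted there depend on the given product.

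The difficulty is that $\iota^*\Phi_{12}$ is the lifting of a form with a pole of order at most one, while the input of $\Psi$ may have a pole of any order. So we must let the lattice $\iota^{-1}(II_{26,2})$ vary and work with all levels at once.

As in [Bo4], we argue by duality. A linear functional which kills the divisors of all quasi-pullbacks gives a family of formal $q$-series of weight $k=1+n/2$. Known results on theta series imply that these series agree with modular forms modulo $\Delta$. In Theorem 3.1 we prove that for $k<12$ such a family consists of modular forms.

The proof of Theorem 3.1 has two parts.

1. A slope argument shows that the approximating modular forms span a vector bundle of finite rank on the tower of modular curves. The use of semistability in place of an auxiliary function goes back to [FW]. A dimension bound is also the first step in the modularity theorem of [BR].
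2. This bundle carries an action of $SL_2(\mathbb Q)$, and in §2 we show that such bundles are successive extensions of line bundles. (For invariant line bundles on correspondences compare [Kr].)

Applications are given in §5. We do not bound $M$ in (0.2). Our results concern denominator functions and multiplicities, and do not give a vertex algebra construction of the Lie superalgebras themselves.

## 1. Borcherds products and quasi-pullbacks

### 1.1. Modular forms and the Weil representation

Put $G=SL_2(\mathbb Q)$. Let $\widetilde G$ be its preimage in the metaplectic group $Mp_2(\mathbb R)$. Let $\widetilde\Gamma$ and $\widetilde B$ be the preimages of $SL_2(\mathbb Z)$ and of the upper triangular subgroup.

The level $N$ is always a multiple of $8$. We lift $\Gamma(N)$ to a normal subgroup of $\widetilde\Gamma$ by the theta multiplier. A right $\widetilde G$-module or $G$-module is *smooth* if each vector is fixed by some $\Gamma(N)$.

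For $k\in\frac12\mathbb Z$ we denote by $S_k\subset M_k\subset M_k^!\subset M_k^{\rm mer}$ the spaces of cusp forms and of holomorphic, weakly holomorphic and meromorphic forms of weight $k$ and of all levels. They are smooth modules under the slash operator $|_k$. The group $\widetilde B$ acts by the same operator on
$$
\mathcal R=\bigcup_N\mathbb C[[q^{1/N}]],\qquad q=e(\tau).
$$
Orders of vanishing at cusps are always measured in $q$, so they are rational numbers. We write $\mathrm{CT}$ for the constant term.

Let $V$ be a rational quadratic space with $Q(x)=(x,x)/2$. Let $\mathcal S(V)$ be the span of the characteristic functions of cosets of lattices in $V$. The Weil representation [We] makes $\mathcal S(V)$ a smooth $\widetilde G$-module, and $\mathcal S(V\oplus K)=\mathcal S(V)\otimes\mathcal S(K)$. For $b=\bigl(\bigl(\begin{smallmatrix}a&\beta\\0&1/a\end{smallmatrix}\bigr),a^{-1/2}\bigr)$ with $a>0$, and for the central element $\zeta=(-1,i)$, we have
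$$
(\varphi|b)(x)=a^{\dim V/2}\,e(\beta Q(x)/a)\,\varphi(x/a),\qquad
(\varphi|\zeta)(x)=i^{-\operatorname{sign}V}\varphi(-x).
\tag{1.1}
$$
If $K$ is positive definite of dimension $d$, then
$$
\theta:\mathcal S(K)\to M_{d/2},\qquad \theta(\varphi)=\sum_{x\in K}\varphi(x)q^{Q(x)},
$$
is $\widetilde G$-equivariant.

### 1.2. Borcherds products

From now on $V$ has signature $(n,2)$ with $n\ge3$. Let $\Omega(V)$ be its domain of type IV. An automorphic form of weight $\kappa$ is a meromorphic function on the cone over $\Omega(V)$ which is homogeneous of degree $-\kappa$ and invariant under an arithmetic group. We also admit roots of such functions, that is, multiplier systems of finite order.

Let $\mathcal Z$ be the complex vector space of pairs $(\kappa,D)$, where $\kappa\in\mathbb C$ and $D$ is a possibly infinite formal linear combination of rational quadratic divisors $\delta^\perp$. An automorphic form $\Psi$ whose divisor is of this kind has the *class*
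$$
[\Psi]=(\operatorname{wt}\Psi,\operatorname{div}\Psi)\in\mathcal Z.
$$
By the Koecher principle, the class determines $\Psi$ up to a constant.

For $\delta\in V$ we put
$$
\langle\delta\rangle=\begin{cases}(1,0)&\text{if }\delta=0,\\ (0,\delta^\perp)&\text{if }Q(\delta)>0,\\ 0&\text{otherwise.}\end{cases}
$$
Thus $\langle a\delta\rangle=\langle\delta\rangle$ for all $a\in\mathbb Q^\times$.

Let $T\subset V$ be an even lattice and let
$$
f=\sum_{\mu\in T^\vee/T}1_\mu\otimes f_\mu\in\bigl(\mathcal S(V)\otimes M^!_{1-n/2}\bigr)^{\widetilde\Gamma},\qquad f_\mu=\sum_j c_\mu(j)q^j,
$$
with $c_\mu(j)\in\mathbb Z$ for $j\le0$. By [Bo3, Theorem 13.3] and the correction to [Bo4], there is an automorphic form $\Psi_f$, the *Borcherds product* of $f$, with
$$
2[\Psi_f]=\sum_{\delta\in T^\vee}c_\delta(-Q(\delta))\,\langle\delta\rangle .
\tag{1.2}
$$
For $T=2U\oplus\langle 2t\rangle$, where $U$ is the hyperbolic plane, these are the exponential liftings of [GN1, Theorem 2.1].

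### 1.3. Quasi-pullbacks

Fix an integer $m\ge1$ such that $d=24m+2-n\ge3$, and write $\Delta^{-m}=\sum b(j)q^j$. By the Hasse–Minkowski theorem there is a positive definite space $K$ of dimension $d$ with
$$
W:=V\oplus K\cong II_{24m+2,2}\otimes\mathbb Q .
$$
Instead of varying the embedding of $V$, we vary an even unimodular lattice $\Lambda\subset W$. All these lattices are isomorphic. Let $\Phi_\Lambda$ be the Borcherds product of $1_\Lambda\otimes\Delta^{-m}$. For $m=1$ it is $\Phi_{12}$.

**Definition 1.1.** The *quasi-pullback* of $\Phi_\Lambda$ is
$$
\Phi_\Lambda|_V=\frac{\Phi_\Lambda(Z)}{\prod_{r}(r,Z)^{b(-Q(r))}}\Bigg|_{\Omega(V)},
$$
where $r$ runs over the non-zero vectors of $\Lambda\cap K$ modulo $\pm1$.

This is a non-zero holomorphic automorphic form. For $0\ne r=(\delta,\kappa)\in V\oplus K$, the divisor $r^\perp$ contains $\Omega(V)$ if $\delta=0$, cuts it along $\delta^\perp$ if $Q(\delta)>0$, and misses it otherwise. Therefore
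$$
2[\Phi_\Lambda|_V]=\sum_{(\delta,\kappa)\in\Lambda}b\bigl(-Q(\delta)-Q(\kappa)\bigr)\,\langle\delta\rangle .
\tag{1.3}
$$

**Example 1.2.** *The forms $\Delta_{35}$ and $\Delta_5$* (compare [GN2]). Let $m=1$. Take a Niemeier lattice $L_h$ with Coxeter number $h$ and a root $\alpha\in L_h$. Put $\Lambda=2U\oplus L_h$ and $V=(2U\oplus\mathbb Z\alpha)\otimes\mathbb Q$.

There are $2h-4$ roots $r\in L_h$ with $(r,\alpha)=1$, and $20h+6$ roots orthogonal to $\alpha$. By (1.3) the quasi-pullback is, up to a constant, the Siegel modular form
$$
F_h=\Delta_{35}\,\Delta_5^{2h-4}
$$
of weight $10h+15$. Hence $\Delta_{35}=F_2$ and $\Delta_5^2=F_3/F_2$. These are the simplest identities of type (0.2).

## 2. Equivariant bundles on modular curves

In this section we study vector bundles on the tower of modular curves which are invariant under all Hecke correspondences.

### 2.1. Definitions

Let $X(N)$ be the compact modular curve of level $N$, and let $\omega_k$ be the line bundle of modular forms of weight $k$. We divide all degrees and slopes on $X(N)$ by $[SL_2(\mathbb Z):\pm\Gamma(N)]$. They are then unchanged under pullback to higher level, and $\deg\omega_k=k/12$.

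We use the following standard facts about bundles on complex projective curves (see [HL, §§1.3, 1.5, 3.2] and [NS]).

- The Harder–Narasimhan filtration commutes with pullback by finite morphisms. So does the socle of a semistable bundle, that is, its largest polystable subbundle of the same slope.
- Tensor products of polystable bundles are polystable.
- A polystable bundle of degree zero has a unique holomorphic connection with unitary monodromy.

Let $\mathbb F=M_0^{\rm mer}$ be the field of all modular functions. For $x\in\mathbb H^*=\mathbb H\cup\mathbb P^1(\mathbb Q)$ let $\mathcal O_x\subset\mathbb F$ be the ring of functions regular at $x$, and let $\mathfrak m_x$ be its maximal ideal.

**Definition 2.1.** An *equivariant bundle* is a finite-dimensional $\mathbb F$-space $\mathcal E$ with a smooth semilinear right action of $G$, together with $\mathcal O_x$-submodules $\mathcal E_x$ for $x\in\mathbb H^*$, such that:

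1. $\mathcal E_x\cdot g=\mathcal E_{g^{-1}x}$ for all $g\in G$;
2. for some $N$ there is a vector bundle on $X(N)$, with space of rational sections $\mathcal E^{\Gamma(N)}$, whose stalks generate the modules $\mathcal E_x$.

An element of $\bigcap_x\mathcal E_x$ is a *cuspidal section* if it lies in $\mathfrak m_x\mathcal E_x$ for all $x\in\mathbb P^1(\mathbb Q)$. We denote the space of cuspidal sections by $S(\mathcal E)$.

Condition 1 identifies the pullback of the bundle under $\tau\mapsto g\tau$, viewed as a map $X(N')\to X(N)$, with its pullback under the natural projection. Tensor products, duals, $G$-stable subspaces and quotients of equivariant bundles are equivariant bundles.

### 2.2. The structure of equivariant bundles

**Lemma 2.2.** *A polystable equivariant bundle of degree zero is trivial, and all its global sections are $G$-invariant.*

*Proof.* The unitary connection is unique and compatible with pullback, so it is $G$-invariant. Hence $G$ acts on the finite-dimensional space of horizontal sections over $\mathbb H$.

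The matrix $\bigl(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\bigr)$ acts as the monodromy around a cusp of $X(N)$. This monodromy is trivial, since the connection is defined on the compact curve. The conjugates of this matrix generate $G$. So every horizontal section is $G$-invariant, and these sections trivialize the bundle on $X(N)$. ∎

**Lemma 2.3.** *Every non-zero equivariant bundle has an equivariant line subbundle. Every equivariant line bundle has a positive power which is equivariantly isomorphic to $\omega_k$ for some even integer $k$.*

*Proof.* Let $\mathcal E'$ be the socle of the first step of the Harder–Narasimhan filtration. Its formation commutes with finite pullback, so it is $G$-stable.

The bundle $\mathcal End(\mathcal E')$ is polystable of degree zero. By Lemma 2.2 its global sections are $G$-invariant, and evaluation at any point identifies them with the full endomorphism algebra of the fibre. The image of an idempotent of rank one is an equivariant line subbundle.

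For a line bundle $\mathcal L$ of degree $\mu\in\mathbb Q$, choose $a>0$ such that $12a\mu$ is an even integer, and apply Lemma 2.2 to $\mathcal L^a\otimes\omega_{-12a\mu}$. ∎

### 2.3. Hecke operators

The group $G$ is dense in $SL_2(\mathbb A_f)$, and a smooth action of $G$ extends uniquely to a smooth action of $SL_2(\mathbb A_f)$. Let $s$ be a vector fixed by $SL_2(\mathbb Z_p)$. We denote by $sT_p$ the *average* of its translates by the double coset
$$
SL_2(\mathbb Z_p)\operatorname{diag}(p,p^{-1})SL_2(\mathbb Z_p)\subset SL_2(\mathbb Q_p).
$$

**Proposition 2.4.** *Let $\mathcal E$ be an equivariant bundle. If $s\in S(\mathcal E)$ is fixed by $SL_2(\mathbb Z_p)$ and $sT_p=s$, then $s=0$.*

*Proof.* Let $\mathcal L\subset\mathcal E$ be an equivariant line subbundle. By induction on the rank, the image of $s$ in $S(\mathcal E/\mathcal L)$ is zero. So $s\in S(\mathcal L)$.

By Lemma 2.3, a root of the Petersson metric is a $G$-invariant metric on $\mathcal L$ over $\mathbb H$. Cuspidal sections decay exponentially in this metric. Integration therefore gives a $G$-invariant inner product on $S(\mathcal L)$.

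Now $s$ is an average of vectors of the same length as $s$, so it equals each of them. In particular it is fixed by $\operatorname{diag}(p,p^{-1})\in SL_2(\mathbb Q_p)$. Choose $j>0$ with $p^j\equiv1$ modulo the prime-to-$p$ part of the level of $s$. Then the rational matrix $\operatorname{diag}(p^j,p^{-j})$ fixes $s$. It also multiplies the order of $s$ at $\infty$ by $p^{2j}$. This order is positive, so it is infinite, and $s=0$. ∎

## 3. A criterion of modularity

Let $k<12m$. A modular form of weight $k$ and of any level is then determined by its expansions modulo $q^m$ at all cusps. In this section we prove that, for a family of formal series indexed by a representation of $\widetilde G$, agreement with modular forms to this precision forces modularity.

**Theorem 3.1.** *Let $m\ge1$ be an integer and let $k\in\frac12\mathbb Z$ with $k<12m$. Let $\mathcal S$ be a smooth $\widetilde G$-module, and let $F:\mathcal S\to\mathcal R$ be a linear map which is $\widetilde B$-equivariant in weight $k$. Assume that there is a $\widetilde\Gamma$-equivariant linear map $P:\mathcal S\to M_k$ such that*
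$$
F(\varphi)-P(\varphi)=O(q^m)\qquad\text{for all }\varphi\in\mathcal S.
\tag{3.1}
$$
*Then $F$ takes values in $M_k$ and is $\widetilde G$-equivariant.*

### 3.1. Translates of the approximation

The group $\widetilde G$ acts semilinearly on the $\mathbb F$-space $\operatorname{Hom}(\mathcal S,M_k^{\rm mer})$ by
$$
(\lambda\cdot g)(\varphi)=\lambda(\varphi|g^{-1})|_kg .
$$
Put $P_g=P\cdot g$. Then $P_\gamma=P$ for $\gamma\in\widetilde\Gamma$. Let $D_g$ be the divisor of $(\Delta|_{12}g)^m$. It is supported at the cusps and has degree $m$.

We claim that for all $\gamma\in\widetilde\Gamma$,
$$
\operatorname{ord}\bigl(P_g(\varphi)|_k\gamma-F(\varphi|\gamma)\bigr)\ \ge\ \operatorname{ord}_{\gamma\infty}D_g .
\tag{3.2}
$$
Write $g\gamma=\gamma'b$ with $\gamma'\in\widetilde\Gamma$ and $b\in\widetilde B$, where $b$ has upper left entry $a>0$. The difference in (3.2) equals $(P-F)(\varphi|\gamma b^{-1})|_kb$. By (3.1) its order is at least $ma^2$, which is the order of $D_g$ at $\gamma\infty$.

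**Lemma 3.2.** *Let $t\ge2$ be an integer, let $\gamma\in\widetilde\Gamma$, and put $g=\operatorname{diag}(t,t^{-1})\gamma^{-1}$. Then $\operatorname{ord}_{\gamma\infty}D_g=mt^2$, and*
$$
\deg\min\bigl(D_g,(t-1)^2D_1\bigr)>m-\frac{2m}t .
$$

*Proof.* We may assume $\gamma=1$. The order of $\Delta(t^2\tau)$ at a cusp with denominator $c$ is $\gcd(c,t^2)^2/t^2$. This equals $t^2$ if $t^2\mid c$. Otherwise it is at most $t^2/4\le(t-1)^2$. Hence the degree in question is
$$
m-\frac{m(2t-1)}{[SL_2(\mathbb Z):\Gamma_0(t^2)]},
$$
and the index is at least $t^2$. ∎

### 3.2. Finiteness of the rank

**Proposition 3.3.** *The maps $P_g$, $g\in\widetilde G$, span a finite-dimensional space over $\mathbb F$.*

*Proof.* Put $\varepsilon=\frac12(m-k/12)>0$ and fix an integer $t_0\ge2m/\varepsilon$. It is enough to show that the restrictions of the $P_g$ to any finite-dimensional subspace $\mathcal S'\subset\mathcal S$ span a space of dimension at most $mt_0^2/\varepsilon$.

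Choose $N$ such that $\Gamma(N)$ fixes $\mathcal S'$ pointwise, and consider the trivial bundle $\mathcal O\otimes\mathcal S'$ on $X(N)$. At the cusp $\gamma\infty$ we define a formal homomorphism from this bundle to $\omega_k$ by
$$
\sigma\Bigl(\sum f_i\otimes\varphi_i\Bigr)=\sum(f_i|_0\gamma)\,F(\varphi_i|\gamma).
$$
After pullback to a higher level, each $P_g$ defines a homomorphism $\mathcal O\otimes\mathcal S'\to\omega_k$. Inequality (3.2) says that
$$
P_g\equiv\sigma\pmod{D_g}.
\tag{3.3}
$$

Let $\mathcal N\subset\mathcal O\otimes\mathcal S'$ be the subsheaf on which $\sigma\equiv0$ modulo $t_0^2D_1$. Then $\deg\mathcal N\ge-mt_0^2$, and every subsheaf of $\mathcal N$ has degree $\le0$. Let $\mathcal N'$ be the step of the Harder–Narasimhan filtration of $\mathcal N$ formed by the slopes $\ge-\varepsilon$. The quotient $\mathcal N/\mathcal N'$ has degree at least $-mt_0^2$, and all its slopes are less than $-\varepsilon$. So
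$$
\operatorname{rk}\mathcal N/\mathcal N'\le mt_0^2/\varepsilon .
\tag{3.4}
$$
Moreover, at every level, *any homomorphism from the pullback of $\mathcal N'$ to a line bundle of degree less than $-\varepsilon$ is zero.*

We show by induction on $t\ge t_0$ that $\sigma\equiv0$ modulo $t^2D_1$ on $\mathcal N'$. For $t=t_0$ this is the definition of $\mathcal N$.

Let $t>t_0$. Take any $\gamma\in\widetilde\Gamma$, and let $g$ be as in Lemma 3.2. By the induction hypothesis and (3.3), $P_g$ maps the pullback of $\mathcal N'$ into
$$
\omega_k\bigl(-\min(D_g,(t-1)^2D_1)\bigr).
$$
The degree of this line bundle is less than $k/12-m+2m/t\le-\varepsilon$. Hence $P_g$ vanishes on $\mathcal N'$. Applying (3.3) again, we see that $\sigma$ vanishes on $\mathcal N'$ to order $mt^2$ at $\gamma\infty$. Since $\gamma$ was arbitrary, the induction is complete.

Thus $\sigma=0$ on $\mathcal N'$. Now let $g\in\widetilde G$ be arbitrary. By (3.3), $P_g$ maps the pullback of $\mathcal N'$ into $\omega_k(-D_g)$, which has degree $-2\varepsilon$. So every $P_g$ vanishes on $\mathcal N'$, and (3.4) gives the required bound. ∎

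### 3.3. The bundle of differences

Let $\mathcal A$ be the $\mathbb F$-span of the differences $P_g-P$. It is finite-dimensional and $\widetilde G$-stable. The action on $\mathbb FP+\mathcal A$ is smooth, and it factors through $G$ because the centre of $\widetilde G$ lies in $\widetilde\Gamma$. For $x\in\mathbb H^*$ put
$$
\mathcal A_x=\{\lambda\in\mathcal A\mid\lambda(\varphi)\text{ is holomorphic at }x\text{ for all }\varphi\in\mathcal S\}.
$$

**Lemma 3.4.** *These data define an equivariant bundle. An element $\lambda\in\mathcal A$ lies in $\mathfrak m_\infty\mathcal A_\infty$ if and only if*
$$
\nu(\lambda):=\inf_{\varphi\in\mathcal S}\operatorname{ord}_\infty\lambda(\varphi)>0 .
$$

*Proof.* Condition 1 of Definition 2.1 is clear. Choose a basis $\lambda_1,\dots,\lambda_r$ of $\mathcal A$ among the differences $P_g-P$, and choose $\varphi_1,\dots,\varphi_r$ with $H=\det(\lambda_i(\varphi_j))\ne0$. Let $\Gamma(N)$ fix all these elements. The forms $\lambda_i(\varphi)$ are holomorphic. So by Cramer's rule
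$$
\bigoplus\mathcal O_x\lambda_i\ \subset\ \mathcal A_x\ \subset\ H_x^{-1}\bigoplus\mathcal O_x\lambda_i,
\tag{3.5}
$$
where $H_x$ is a local equation of the divisor of $H$.

*Interior points.* For $x\in\mathbb H$, the ring $\mathcal O_x$ is unramified over the corresponding local ring of $X(N)$ and has the same residue field. By (3.5), $\mathcal A_x$ is generated by a unique lattice over that local ring. This lattice depends only on the image of $x$ in $X(N)$. It is spanned by the $\lambda_i$ at all but finitely many points.

*Cusps.* By equivariance it is enough to treat $\infty$. The function $\nu$ is an additive ultrametric norm on $\mathcal A$. By Cramer's rule it differs by a bounded amount from $\sum f_i\lambda_i\mapsto\min\operatorname{ord}f_i$. So it extends by continuity to the spaces $\bigoplus\mathbb C((q^{1/N'}))\lambda_i$ for $N\mid N'$.

The field $\mathbb C((q^{1/N}))$ is complete and discretely valued, so for $N'=N$ the norm has an orthogonal basis $e_1,\dots,e_r$. By density we may take $e_i\in\mathcal A^{\Gamma(N)}$.

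This basis stays orthogonal for every $N'$. Indeed, the translation $\tau\mapsto\tau+N$ preserves $\nu$ and has finite order, so the projections to its eigenspaces do not decrease $\nu$. These eigenspaces are the spaces $q^{j/N'}\bigoplus\mathbb C((q^{1/N}))e_i$. Therefore
$$
\nu\Bigl(\sum f_ie_i\Bigr)=\min_i\bigl(\operatorname{ord}f_i+\nu(e_i)\bigr),\qquad f_i\in\mathbb F .
$$

In particular the values of $\nu$ on $\mathcal A\setminus\{0\}$ form finitely many cosets of $\mathbb Q$ in $\mathbb R$. The matrix $\operatorname{diag}(2,\frac12)$ multiplies $\nu$ by $4$. So for each $i$ we have $(4^a-4^b)\nu(e_i)\in\mathbb Q$ for some $a\ne b$, and hence $\nu(e_i)\in\mathbb Q$.

After raising the level and multiplying the $e_i$ by suitable functions, we may assume $\nu(e_i)=0$. Then $\mathcal A_\infty=\bigoplus\mathcal O_\infty e_i$, and both statements follow. ∎

*Proof of Theorem 3.1.* By (3.2) and Lemma 3.4, all differences $P_g-P$ lie in $S(\mathcal A)$. In particular $PT_2-P$ lies in the finite-dimensional space $S(\mathcal A)^{SL_2(\mathbb Z)}$. By Proposition 2.4 the operator $T_2-1$ is invertible on this space. So there is $s\in S(\mathcal A)^{SL_2(\mathbb Z)}$ such that $P^*=P-s$ satisfies $P^*T_2=P^*$.

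For an odd prime $p$, the cuspidal section $P^*T_p-P^*$ is fixed by $T_2$, so it is zero. Now let $g\in G$, and choose $p$ with $g\in SL_2(\mathbb Z_p)$. The cuspidal section $P^*\cdot g-P^*$ is fixed by $SL_2(\mathbb Z_p)$ and by $T_p$, so it is zero too. Thus $P^*:\mathcal S\to M_k$ is $\widetilde G$-equivariant.

The map $F-P^*$ is therefore $\widetilde B$-equivariant. All its values have order at least $\eta=\min(m,\nu(s))>0$. Applying $\operatorname{diag}(t,t^{-1})$, we see that all its values have order at least $t^2\eta$, for every $t$. Hence $F=P^*$. ∎

## 4. Generation of Borcherds products

### 4.1. Theta series

We need two facts about the Weil representation. The first is due to Skoruppa and to Nebe, Rains and Sloane [NRS]; a proof is also contained in [MS].

**Proposition 4.1.** *If $W$ contains an even unimodular lattice, then $\mathcal S(W)^{\widetilde\Gamma}$ is spanned by the functions $1_\Lambda$, where $\Lambda\subset W$ is even unimodular.*

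In these references the statement reads: if a discriminant form has a self-dual isotropic subgroup, then the characteristic functions of such subgroups span the invariants of its Weil representation. We apply it to $N^{-1}\Lambda_0/N\Lambda_0$ for a fixed even unimodular $\Lambda_0$.

The second fact is a form of the basis problem (compare [Ra], [Mu]). We derive it from the Rallis inner product formula.

**Proposition 4.2.** *If $K$ is positive definite of dimension $d\ge6$, then $\theta(\mathcal S(K))\supset S_{d/2}$.*

*Proof.* The image of $\theta$ is stable under Hecke operators. At each level, a Hecke operator at a large prime has no common eigenvalue on cusp forms and on Eisenstein series. So it is enough to show that no non-zero cusp form is orthogonal to the image.

Suppose the contrary. Then there is an irreducible cuspidal representation $\pi=\otimes\pi_v$ of $SL_2(\mathbb A)$, or of its double cover, with $\pi_\infty$ of lowest weight $d/2$, whose holomorphic vectors $f$ are all orthogonal to the image. The group $O(K)(\mathbb A_f)$ preserves $\mathcal S(K)$, and $O(K)(\mathbb R)$ fixes the Gaussian $\varphi_\infty$. So the theta lifting of such an $f$ to $O(K)(\mathbb A)$ vanishes for every test function $\varphi_\infty\otimes\varphi$.

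Since $K$ is anisotropic, the Rallis inner product formula applies ([Ra], [KR], [Li]; see [GQT, §1]). For factorizable data it says that the squared norm of the lifting is a non-zero multiple of
$$
\prod_vZ_v,\qquad Z_v=\int_{SL_2(\mathbb Q_v)}\langle\omega_v(g)\varphi_v,\varphi_v\rangle\,\overline{\langle\pi_v(g)f_v,f_v\rangle}\,dg,
$$
where $\omega_v$ is the local Weil representation. The integrals converge absolutely because $d>4$.

At unramified primes the Cartan decomposition gives $Z_p=1+O(p^{-3/2})$. This uses only unitarity if $d\ge7$, and Deligne's bound if $d=6$. Also $Z_\infty\ne0$ by Schur orthogonality, since $\varphi_\infty$ generates a copy of $\pi_\infty$. To reach a contradiction it remains to make $Z_p\ne0$ at any given prime.

Write $K_p=(U\otimes\mathbb Q_p)\oplus K'$. Then $\omega_p\cong\mathcal S(\mathbb Q_p^2)\otimes\omega'$, where $SL_2$ acts linearly on $\mathbb Q_p^2$ and $\omega'$ is the Weil representation of $K'$. The unipotent group $\{u(\beta)\mid\beta\in\mathbb Q_p\}$ acts non-trivially on $\pi_p$. So we can choose $f_p$ whose spectral measure $\mu$ for this group has a point $y\ne0$ in its support.

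Since $\dim K'\ge4$, there is $x\in K'$ with $Q(x)=y$. Let $\varphi'$ be the characteristic function of a small compact open neighbourhood of $x$. The push-forward of $\varphi'\,dx$ under $Q$ has a locally constant, compactly supported density $\xi\ge0$, with $\xi(y)>0$.

Let $J$ be a small compact open subgroup fixing $\varphi'$ and $f_p$. Let $x_0\in\mathbb Q_p^2$ be a non-zero vector fixed by all $u(\beta)$. For $\varphi_p=1_{x_0J}\otimes\varphi'$ the integrand of $Z_p$ is supported on $J\{u(\beta)\}J$, and up to positive factors
$$
Z_p=\int_{\mathbb Q_p}\langle\omega'(u(\beta))\varphi',\varphi'\rangle\,\overline{\langle\pi_p(u(\beta))f_p,f_p\rangle}\,d\beta=\int\xi\,d\mu>0 .
$$
This is the required contradiction. ∎

### 4.2. The main theorem

**Theorem 4.3.** *Let $m\ge1$, and let $V$ be a rational quadratic space of signature $(n,2)$ with $3\le n\le24m-4$. For every Borcherds product $\Psi$ on $\Omega(V)$ there are even unimodular lattices $\Lambda_1,\dots,\Lambda_r\subset W$, integers $M>0$, $a_1,\dots,a_r$, and a constant $C\ne0$ such that*
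$$
\Psi^M=C\prod_{i=1}^r\bigl(\Phi_{\Lambda_i}|_V\bigr)^{a_i}.
\tag{4.1}
$$

*Proof.* Put $k=1+n/2$. Then $k<12m$, $d\ge6$ and $d/2=2-(k-12m)$.

Let $\ell$ be a linear functional on $\mathcal Z$ which vanishes on all classes $[\Phi_\Lambda|_V]$. We shall prove that $\ell[\Psi]=0$. Define $F:\mathcal S(V)\to\mathcal R$ by
$$
F(\varphi)=\sum_{j\ge0}\ell\Bigl(\sum_{Q(\delta)=j}\varphi(\delta)\langle\delta\rangle\Bigr)q^j .
\tag{4.2}
$$
By (1.1) and the relation $\langle a\delta\rangle=\langle\delta\rangle$, the map $F$ is $\widetilde B$-equivariant in weight $k$.

*Step 1.* Define a functional $I$ on $\mathcal S(W)=\mathcal S(V)\otimes\mathcal S(K)$ by
$$
I(\varphi\otimes\psi)=\mathrm{CT}\bigl(F(\varphi)\,\theta(\psi)\,\Delta^{-m}\bigr).
$$
By (1.3), $I(1_\Lambda)=2\ell[\Phi_\Lambda|_V]=0$. By Proposition 4.1, $I$ vanishes on all $\widetilde\Gamma$-invariant vectors.

Let $\sum\varphi_i\otimes h_i\in\mathcal S(V)\otimes S_{d/2}$ be $\widetilde\Gamma$-invariant. By Proposition 4.2 it has a preimage under $1\otimes\theta$. Averaging over a finite quotient of $\widetilde\Gamma$, we may take the preimage to be invariant. Hence
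$$
\mathrm{CT}\Bigl(\sum_iF(\varphi_i)\,\Delta^{-m}\,h_i\Bigr)=0 .
\tag{4.3}
$$

*Step 2.* We use Serre duality on modular curves in the following form (see [Bo4, §3]). For a representation of $\widetilde\Gamma$ with finite image, a principal part invariant under $\widetilde\Gamma\cap\widetilde B$ comes from a weakly holomorphic form of weight $w$ if and only if its residue pairing with all cusp forms of weight $2-w$ for the dual representation vanishes.

Decompose $\mathcal S(V)$ into finite-dimensional $\widetilde\Gamma$-modules. On each of them, (4.3) is exactly this condition for the principal part of $F\Delta^{-m}$, with $w=k-12m$. Multiplying the resulting forms by $\Delta^m$, we obtain a $\widetilde\Gamma$-equivariant map $P:\mathcal S(V)\to M_k$ satisfying (3.1). By Theorem 3.1, $F$ is a $\widetilde G$-equivariant map to $M_k$.

*Step 3.* Let $\Psi=\Psi_f$. By (1.2),
$$
2\ell[\Psi]=\mathrm{CT}\Bigl(\sum_\mu F(1_\mu)f_\mu\Bigr).
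$$
The sum is a weakly holomorphic form of weight $2$ for $SL_2(\mathbb Z)$, so its constant term is zero.

Since $\ell$ was arbitrary, $[\Psi]$ is a finite complex linear combination of the classes $[\Phi_\Lambda|_V]$. All these classes have rational coordinates, so the coefficients can be taken rational. Clearing denominators and applying the Koecher principle, we get (4.1). ∎

**Remark 4.4.** The case $m=1$ is (0.2). That statement cannot hold for all $V$ when $n\ge24$. Indeed, a space $V$ whose anisotropic kernel at some prime has dimension at least $3$ does not then embed in $II_{26,2}\otimes\mathbb Q$. We do not know whether (0.2) holds for $n=21,22,23$.

## 5. Some applications

In this section $m=1$ and $3\le n\le20$.

### 5.1. Denominator identities

Let $v,v'\in V$ be isotropic vectors with $(v,v')=1$, and let $S$ be their orthogonal complement in $V$. We use the tube coordinate
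$$
Z(z)=z+v'-Q(z)v
$$
both for $V$, where $z\in S\otimes\mathbb C$, and for $W$, where $z\in(S\oplus K)\otimes\mathbb C$.

Let $\Lambda\subset W$ be even unimodular, and let $cv$, $c>0$, be primitive in $\Lambda$. There is an isotropic vector of $\Lambda$ having product $1$ with $cv$. It has the form $c^{-1}Z(u)$ with $u\in S\oplus K$. The Eichler transformation $Z(z)\mapsto Z(z-u)$ takes $\Lambda$ to
$$
\mathbb Z\,cv\oplus\mathbb Z\,c^{-1}v'\oplus L,\qquad II_{25,1}\cong L\subset S\oplus K .
$$
So, up to a constant, $\Phi_\Lambda(Z(z))$ is the function (0.1) for the lattice $L$, evaluated at $(z-u)/c$. We write $\bar\alpha$ for the projection of $\alpha\in L$ to $S$.

**Theorem 5.1.** *(a) At each zero-dimensional cusp, every Borcherds product on $\Omega(V)$ has a power which is, up to a constant, a product of integral powers of series*
$$
\sum_{w\in\mathcal W}\det(w)\sum_{j\ge1}\tau(j)\prod_{r}(r,jw\rho)\;e\bigl(-j(w\rho,z-u)/c\bigr).
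\tag{5.1}
$$
*Here $r$ runs over the roots of $\Lambda\cap K$ modulo $\pm1$.*

*(b) Suppose that a Borcherds product*
$$
\Psi=e(-(\varrho,z))\prod_{\beta>0}\bigl(1-e(-(\beta,z))\bigr)^{\operatorname{mult}\beta}
$$
*is the denominator function of a Lorentzian Kac–Moody superalgebra. Let $(L_i,c_i,u_i)$ correspond to the lattices $\Lambda_i$ in (4.1). Then $M\varrho=\sum a_i\bar\rho_i/c_i$ for suitable Weyl vectors $\rho_i$ of $L_i$, and for $\beta>0$,*
$$
M\sum_{j\ge1}\frac{\operatorname{mult}(\beta/j)}j
=\sum_i a_i\sum_{j\ge1}\frac1j\sum_{\substack{\alpha\in L_i\\ j\bar\alpha=c_i\beta}}
e\Bigl(\frac{j(\alpha,u_i)}{c_i}\Bigr)\,p_{24}\bigl(1-Q(\alpha)\bigr).
\tag{5.2}
$$
*All sums in (5.2) are finite.*

*Proof.* For $z\in S\otimes\mathbb C$ and small $\kappa\in K\otimes\mathbb C$, Definition 1.1 gives
$$
\Phi_\Lambda(Z(z+\kappa))=\prod_r(r,\kappa)\cdot\bigl(\Phi_\Lambda|_V(Z(z))+O(\kappa)\bigr).
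$$
Apply the operator $\prod_r\partial_r$ at $\kappa=0$. It takes the real polynomial $\prod_r(r,\kappa)$ to a positive number. The sum side of (0.1) now shows that $\Phi_\Lambda|_V$ is proportional to (5.1). So (a) follows from Theorem 4.3.

For (b), take a point $y$ of the Weyl chamber of $\Psi$ which is not orthogonal to any non-zero vector of $S$. For each $L_i$ choose a Weyl chamber containing $y$ in its closure. In the product side of (0.1), the factors with $\bar\alpha=0$ contribute only a constant to the quasi-pullback. The other positive roots are those with $(\bar\alpha,y)<0$. Take logarithms in (4.1), with $\operatorname{Im}z$ near a large multiple of $y$. The linear terms give the formula for $\varrho$, and the coefficients of $e(-(\beta,z))$ give (5.2). ∎

For $n=3$ the theorem applies to every exponential lifting for every paramodular group, and in particular to those used as denominator functions in [GN1, §5.1].

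### 5.2. Divisors on moduli spaces of K3 and Abelian surfaces

Let $T=2U\oplus T_0$ be an even lattice of signature $(n,2)$, and put $V=T\otimes\mathbb Q$. Let $\Gamma\subset O^+(T)$ be the subgroup acting trivially on $T^\vee/T$. We let $\Gamma$ act on $W$, trivially on $K$. The orbit of an even unimodular lattice $\Lambda$ is finite, and we put
$$
\Phi_\Lambda^\Gamma=\prod_{\Lambda'\in\Gamma\Lambda}\Phi_{\Lambda'}|_V .
$$
This is an automorphic form for $\Gamma$, the analogue of the multiplicative symmetrisation of [GN1, §3.1]. Its weight and divisor are given by (1.3). They define a relation in $\operatorname{Pic}(\Gamma\backslash\Omega(V))\otimes\mathbb Q$ between the Hodge class and rational quadratic divisors.

**Theorem 5.2.** *The relations defined by the forms $\Phi_\Lambda^\Gamma$ span all linear relations between the Hodge class and the rational quadratic divisors in $\operatorname{Pic}(\Gamma\backslash\Omega(V))\otimes\mathbb Q$.*

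*Proof.* A multiple of any relation is the class of a meromorphic automorphic form for $\Gamma$. Since $T$ contains $2U$, Eichler's criterion shows that, after taking a further multiple, its divisor is an integral combination of Heegner divisors. For such lattices, Bruinier's converse theorem [Br, Theorem 5.12] says that a form with such a divisor is a Borcherds product up to a constant.

By Theorem 4.3 its class is a rational combination of classes $[\Phi_\Lambda|_V]$. Averaging this identity over $\Gamma$ replaces each $[\Phi_\Lambda|_V]$ by a multiple of $[\Phi_\Lambda^\Gamma]$. ∎

For $T=2U\oplus\langle2t\rangle$ we obtain all relations between Humbert surfaces in the moduli space of $(1,t)$-polarized Abelian surfaces.

For $T=2U\oplus2E_8\oplus\langle2t\rangle$ the quotient is the moduli space of quasi-polarized K3 surfaces of degree $2t$. Its rational Picard group is generated by Noether–Lefschetz divisors [BLMM]. So in every degree we obtain a presentation of this group in which all relations come from $\Phi_{12}$.

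## References

[BLMM] N. Bergeron, Z. Li, J. Millson, C. Moeglin, *The Noether–Lefschetz conjecture and generalizations*, Invent. Math. 208 (2017).

[Bo1] R. Borcherds, *The monster Lie algebra*, Adv. Math. 83 (1990).

[Bo2] R. Borcherds, *Automorphic forms on $O_{s+2,2}(\mathbb R)$ and infinite products*, Invent. Math. 120 (1995).

[Bo3] R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).

[Bo4] R. Borcherds, *The Gross–Kohnen–Zagier theorem in higher dimensions*, Duke Math. J. 97 (1999); correction, ibid. 105 (2000).

[BKPS] R. Borcherds, L. Katzarkov, T. Pantev, N. Shepherd-Barron, *Families of K3 surfaces*, J. Algebraic Geom. 7 (1998).

[Br] J. H. Bruinier, *Borcherds products on $O(2,l)$ and Chern classes of Heegner divisors*, Lecture Notes in Math. 1780, Springer, 2002.

[BR] J. H. Bruinier, M. Westerholt-Raum, *Kudla's modularity conjecture and formal Fourier–Jacobi series*, Forum Math. Pi 3 (2015).

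[FW] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).

[GQT] W. T. Gan, Y. Qiu, S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. 198 (2014).

[GHS] V. Gritsenko, K. Hulek, G. K. Sankaran, *The Kodaira dimension of the moduli of K3 surfaces*, Invent. Math. 169 (2007).

[GN1] V. Gritsenko, V. Nikulin, *Automorphic forms and Lorentzian Kac–Moody algebras. Part II*, Internat. J. Math. 9 (1998); alg-geom/9611028.

[GN2] V. Gritsenko, V. Nikulin, *Lorentzian Kac–Moody algebras with Weyl groups of 2-reflections*, Proc. London Math. Soc. 116 (2018).

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge Univ. Press, 2010.

[Kr] R. Krishnamoorthy, *Correspondences without a core*, Algebra Number Theory 12 (2018).

[KR] S. Kudla, S. Rallis, *On the Weil–Siegel formula*, J. Reine Angew. Math. 387 (1988).

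[LO] R. Laza, K. O'Grady, *Birational geometry of the moduli space of quartic K3 surfaces*, arXiv:1607.01324.

[Li] J.-S. Li, *Non-vanishing theorems for the cohomology of certain arithmetic quotients*, J. Reine Angew. Math. 428 (1992).

[LW] J. Li, H. Wang, *Finiteness of strongly reflective modular forms*, arXiv:2611.16819.

[Ma] S. Ma, *Quasi-pullback of Borcherds products*, arXiv:1801.08333.

[Mu] M. K.-H. Müller, *The basis problem for modular forms for the Weil representation*, arXiv:2407.01205.

[MS] M. K.-H. Müller, N. R. Scheithauer, *The invariants of the Weil representation of $SL_2(\mathbb Z)$*, arXiv:2208.01921.

[NS] M. S. Narasimhan, C. S. Seshadri, *Stable and unitary vector bundles on a compact Riemann surface*, Ann. of Math. 82 (1965).

[NRS] G. Nebe, E. Rains, N. Sloane, *Self-dual codes and invariant theory*, Springer, 2006.

[Ra] S. Rallis, *Injectivity properties of liftings associated to Weil representations*, Compositio Math. 52 (1984).

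[SWW] K. Sun, H. Wang, B. Williams, *Singular automorphic products and BKM algebras*, arXiv:2609.15658.

[We] A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964).
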